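\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.4cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbf E}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cK}{\mathcal K}
\newcommand{\cB}{\mathcal B}
\newcommand{\DD}{\mathbb D}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\hs}[1]{\|#1\|_{\mathrm{hs}}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
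\DeclareMathOperator{\supp}{supp}

\title[Edge universality without fullness]{Correlated Random Matrices: Edge Universality without Fullness and a Criterion for the Symmetry Class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We give necessary and sufficient conditions for GOE and GUE statistics at a regular edge, extreme or internal, of a correlated Hermitian random matrix with flat self-energy. The covariance of the entries may be degenerate. The answer depends on one deterministic number $\nu$, the smallest singular value of a crossed stability operator. The limit is the $\mathrm{Airy}_1$ point process if and only if $N^{1/3}\nu\to0$, and it is the $\mathrm{Airy}_2$ point process if and only if $N^{1/3}\nu\to\infty$. For real symmetric matrices, and for $\nu\ge N^{-1/3+\eps}$, the convergence has a polynomial rate.
\end{abstract}
\maketitle

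\section{Introduction}

The largest eigenvalues of the GUE and the GOE fluctuate according to the laws found by Tracy and Widom \cite{TW}. Soshnikov \cite{So} obtained the same laws for symmetrically distributed Wigner matrices by computing high moments. Resolvent methods later covered general Wigner matrices \cite{EYY}, deformed ensembles \cite{LS,KY} and stochastic variance profiles \cite{BEY}. The analysis of Dyson Brownian motion at the edge by Landon and Yau \cite{LY} made correlated entries accessible. Adhikari and Che \cite{AC} treated a class of Gaussian models. Alt, Erd\H{o}s, Kr\"uger and Schr\"oder \cite{AEKS} proved universality at all regular edges for matrices with arbitrary expectation and polynomially decaying correlations. Erd\H{o}s, Henheik and Riabov \cite{EHR} gave a new proof that also covers cusps.

The theorem of \cite{AEKS} uses two lower bounds on the random part $W$ of the matrix. \emph{Flatness} says that $\av{\mathbf x,W\mathbf y}$ has variance of order $1/N$ for all unit vectors, and it suffices for the local law. \emph{Fullness} says that the covariance of $W$ dominates a multiple of the GOE or GUE covariance. It is assumed in both \cite{AEKS} and \cite{EHR}, because the three-step strategy extracts a GOE or GUE component from the model. Fullness excludes every linear constraint on the entries, and it excludes a real Wigner matrix with a complex expectation. It also prescribes the symmetry class in advance.

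In this paper we remove fullness. For real symmetric matrices the conclusion of \cite{AEKS} remains true as it stands. For complex matrices it does not, and we determine exactly when it holds. To each edge we attach a number $\nu\ge0$, computed from the first two moments, which measures the failure of time-reversal symmetry at that edge. The statistics are those of the GOE precisely when $N^{1/3}\nu\to0$, and those of the GUE precisely when $N^{1/3}\nu\to\infty$. The models of \cite{AEKS} have $\nu=0$ or $\nu\sim1$.

The scale $N^{-1/3}$ is familiar from the Pandey--Mehta ensemble $\mathrm{GOE}+\sqrt t\,\mathrm{GUE}$ \cite{PM}, whose edge crossover was computed by Forrester, Nagao and Honner \cite{FNH}. Feldheim and Sodin \cite{FS} and, more generally, Eisley and Zhang \cite{EZ} proved that this crossover is universal for Wigner versions of the ensemble. There the real structure is given and the entries are independent. In our setting the real structure has to be constructed from the covariance. We do not identify the limit when $N^{1/3}\nu$ is of order one; we prove only that it is neither of the two Airy processes.

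The proof goes through microscopic loop equations, which characterise the Airy processes by a theorem of Bourgade and Huang \cite{BH}. They also observed that quantum unique ergodicity is the input needed to close these equations in inhomogeneous models. Guionnet, Huang and Wang \cite{GHW} carried this out in the bulk for polynomials of Wigner matrices of a prescribed symmetry class. Their work is the closest to ours in method. As in \cite{GHW}, we obtain a weak form of ergodicity from a two-resolvent estimate in expectation and the positivity argument of \cite{CES}. The new feature here is that the loop equations do not close: they contain the overlaps of the eigenvectors with their time reversals. We derive a second equation for these overlaps, and the two equations together force the overlap matrix to be asymptotically the identity or zero. To obtain a rate we use that loop equations express stationarity under Dyson Brownian motion, an idea from \cite{LS,HMY}. The local law and the rigidity of \cite{AEKS} are used throughout.

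Section \ref{sec:main} states the results. The loop equations are proved in Section \ref{sec:loop}, with the deterministic part deferred to Section \ref{sec:mde}. Universality is deduced in Section \ref{sec:univ}.

\subsection*{Notations}
We write $f\lesssim g$ for $f\le Cg$ with $C$ independent of $N$, and $f\sim g$ if also $g\lesssim f$. For Hermitian matrices these relations refer to quadratic forms. The transpose and the entrywise conjugate of $R$ are $R^\top$ and $\bar R$. We set $\av R=N^{-1}\Tr R$, $\hs R^2=\av{R^*R}$ and $\|R\|_{\max}=\max|R_{ab}|$, and $\|R\|$ is the operator norm. Adjoints and singular values of linear maps on matrices refer to $\hs\cdot$. An event has \emph{very high probability} if its complement has probability $O(N^{-D})$ for every $D$. We write $X\prec Y$, or $X=O_\prec(Y)$, if $|X|\le N^\epsilon Y$ with very high probability for every $\epsilon>0$. The GOE and GUE have off-diagonal variance $1/N$, and their edge scaling limits are the point processes $\mathrm{Airy}_1$ and $\mathrm{Airy}_2$.

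\section{Main results}\label{sec:main}

Let $H=A+W$ be an $N\times N$ Hermitian random matrix with $A=\E H$ and eigenvalues $\lambda_1\le\dots\le\lambda_N$. Real symmetric matrices are a special case. The covariance of $W$ defines two self-adjoint maps,
\[
\cS[R]=\E\,WRW,\qquad \cT[R]=\E\,WR\bar W .
\]
For $\Im z>0$ let $M(z)$ be the unique solution \cite{HRS} of the Matrix Dyson equation
\begin{equation}\label{mde}
-M(z)^{-1}=z-A+\cS[M(z)],\qquad \Im M(z)>0,
\end{equation}
and let $\varrho(x)=\pi^{-1}\Im\av{M(x+\ii0)}$ be the self-consistent density of states. Entries of $W$ carry labels $\alpha=(a,b)$. The distance between labels respects the Hermitian symmetry:
\[
\dist(ab,cd)=\min\{|a-c|+|b-d|,\ |a-d|+|b-c|\}.
\]
We fix an energy $\tau$, which may depend on $N$, and keep the lettering of the assumptions in \cite{AEKS}. All constants in them are independent of $N$.

\smallskip\noindent\textbf{Assumption (A)} (Bounded expectation). $\|A\|\le C$.

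\smallskip\noindent\textbf{Assumption (B)} (Finite moments). $\E|\sqrt Nw_\alpha|^q\le C_q$ for all $q$ and $\alpha$.

\smallskip\noindent\textbf{Assumption (CD)} (Decay of correlations). For some $s_*>12$ and all $k\ge2$, the joint cumulants satisfy
\begin{equation}\label{cd}
|\kappa(f_1(W),\dots,f_k(W))|\le C_k\prod_{j=1}^k\|f_j(W)\|_{L^k}\prod_{\{i,j\}\in T_{\min}}\big(1+\dist(\supp f_i,\supp f_j)\big)^{-s_*}.
\end{equation}
Here $\supp f$ is the set of labels on which $f$ depends, and $T_{\min}$ is a minimal spanning tree for these distances. The bound is required when the supports have positive mutual distances, and when each $f_j$ is a single entry.

\smallskip\noindent\textbf{Assumption (E)} (Flatness). $c\av R\le\cS[R]\le C\av R$ for all $R\ge0$.

\smallskip\noindent\textbf{Assumption (G)} (Bounded solution). $\|M(z)\|\le C$ for $|\Re z-\tau|\le c$ and $0<\Im z\le1$.

\smallskip
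In \eqref{cd} we have made the normalisation of the $f_j$ explicit. This is the form in which the condition yields the hypotheses (C), (D) of \cite{EKS}, under which the results of \cite{AEKS} hold. The assumption of \cite{AEKS} that we omit is fullness,
\begin{equation}\label{full}
N\,\E|\Tr EW|^2\ge c\Tr E^2\quad\text{for all $E$ in the symmetry class of $H$.}\tag{F}
\end{equation}

\begin{definition}[Regular edge]
A point $\tau\in\partial\supp\varrho$ is a \emph{regular right edge} if $\varrho$ vanishes immediately to its right and $\varrho(x)/\sqrt{\tau-x}\to\gamma^{3/2}/\pi$ as $x\uparrow\tau$, with a slope $\gamma\sim1$.
\end{definition}

Left edges are covered by passing to $-H$. By \cite{AEKS}, the limit $M:=M(\tau)$ exists and is Hermitian, and $i_0:=N\int_{-\infty}^\tau\varrho$ is an integer. From now on $M$ without an argument means $M(\tau)$.

\begin{definition}[Time-reversal defect]
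The \emph{stability operator} and the \emph{crossed stability operator} at $\tau$ are
\[
\cB[R]=R-M\cS[R]M,\qquad \cB_\times[R]=R-M\cT[R]\bar M .
\]
The \emph{defect} of the edge is $\nu:=\min\{\hs{\cB_\times[R]}:\hs R=1\}$.
\end{definition}

In the physics literature $\cB_\times^{-1}$ would be called the Cooperon. With $z(\zeta)=\tau+\zeta/(\gamma N^{2/3})$ and $G(\zeta)=(H-z(\zeta))^{-1}$ we introduce the microscopic quantities
\[
x_i=\gamma N^{2/3}(\lambda_i-\tau),\qquad g_i(\zeta)=\frac1{x_i-\zeta},\qquad s(\zeta)=\frac{N^{1/3}}\gamma\av{G(\zeta)-M}.
\]
Thus $s$ differs from $\sum_ig_i$ by a real constant. Let $\DD_\delta=\{\zeta:|\zeta|\le N^\delta,\ |\Im\zeta|\ge N^{-\delta}\}$. A \emph{$(\delta,k)$-observable} is a random variable
\[
\Phi=\varphi(S_1,\dots,S_r),\qquad S_m=\int s\dd\mu_m,\qquad r\le N^\delta,
\]
of the following kind. The $\mu_m$ are complex measures on $\DD_\delta$ of total variation at most $N^\delta$, symmetric under complex conjugation so that $S_m$ is real. The function $\varphi\colon\mathbb R^r\to\mathbb C$ and its partial derivatives of order at most two are bounded by $N^\delta(1+|S|)^k$. We write $\nabla\Phi[f]=\sum_m\partial_m\varphi(S)\int f\dd\mu_m$. Our main technical result is the following pair of equations.

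\begin{theorem}[Loop equations]\label{thm:loop}
Assume (A), (B), (CD), (E), (G) at a regular right edge $\tau$, and fix $0<\eps\le1/6$. There is a random symmetric matrix $p$, with non-negative entries and row sums at most one, for which the following holds. Put
\[
\Pi(\zeta,\xi)=\sum_{i,j}p_{ij}g_i(\zeta)g_j(\xi),\qquad \Pi_0(\zeta,\xi)=\sum_ig_i(\zeta)g_i(\xi)=\frac{s(\zeta)-s(\xi)}{\zeta-\xi}.
\]
For every $k$ and $\delta\le\delta_0(\eps,k)$, uniformly in $\zeta\in\DD_\delta$ and in $(\delta,k)$-observables $\Phi$,
\begin{equation}\label{loop1}
\E\Big[\big(s(\zeta)^2-\zeta+\Pi(\zeta,\zeta)\big)\Phi+\nabla\Phi\big[\partial_\xi(\Pi_0+\Pi)(\zeta,\cdot)\big]\Big]=O(N^{-\eps/100}).
\end{equation}
One may take $p=I$ if $H$ is real, and $p=0$ if $\nu\ge N^{-1/3+\eps}$. If $\nu<N^{-1/3+\eps}$, there is a deterministic $a\in\mathbb C$ with $|a|\sim N^{1/3}\nu$ such that, uniformly in $\zeta,\xi\in\DD_\delta$,
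\begin{equation}\label{loop2}
\E\sum_{i,j}p_{ij}g_i(\zeta)g_j(\xi)\big(a+s(\zeta)+s(\xi)+g_j(\zeta)+g_i(\xi)\big)=1+O\big((1+|a|)N^{-\eps/100}\big).
\end{equation}
\end{theorem}

\begin{theorem}[Edge universality]\label{thm:univ}
Assume (A), (B), (CD), (E), (G) at a regular right edge $\tau$.
\begin{enumerate}[(i)]
\item In the sense of finite-dimensional distributions, $(x_{i_0},x_{i_0-1},\dots)$ converges to $\mathrm{Airy}_1$ if and only if $N^{1/3}\nu\to0$. It converges to $\mathrm{Airy}_2$ if and only if $N^{1/3}\nu\to\infty$.
\item Suppose that $H$ is real and $U$ is a GOE matrix, or that $\nu\ge N^{-1/3+\eps}$ for a fixed $\eps>0$ and $U$ is a GUE matrix. For every $k$ there is $c>0$ such that, for $\|F\|_\infty+\|\nabla F\|_\infty\lesssim1$,
\begin{equation}\label{rate}
\Big|\E F\big((x_{i_0-j})_{j=0}^k\big)-\E F\big((N^{2/3}(\lambda_{N-j}(U)-2))_{j=0}^k\big)\Big|\lesssim N^{-c}.
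\end{equation}
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
Under the assumptions of Theorem \ref{thm:univ} the following hold.
\begin{enumerate}[(i)]
\item If $H$ satisfies \eqref{full} in the complex class, then $\nu\sim1$. Hence Theorem \ref{thm:univ}(ii) contains the universality theorem of \cite{AEKS}.
\item Let $W$ be a real Wigner matrix with off-diagonal variance $1/N$, and let $A$ be complex Hermitian. The limit is $\mathrm{Airy}_1$ if and only if $N^{1/6}\hs{A-\bar A}\to0$, and $\mathrm{Airy}_2$ if and only if $N^{1/6}\hs{A-\bar A}\to\infty$.
\end{enumerate}
\end{corollary}

\begin{remark}[A real model that is flat but not full]
Divide a real Wigner matrix with the GOE covariance into $3\times3$ blocks, and replace each block by its traceless part. The covariance of the result $W$ has a kernel of dimension of order $N^2$. For unit vectors, $\E|\av{\mathbf x,W\mathbf y}|^2$ equals $2/N$ times the squared Frobenius distance from $Z=\frac12(\bar{\mathbf x}\mathbf y^\top+\mathbf y\mathbf x^*)$ to the matrices $Y\otimes I_3$. As $Z$ has rank at most two, this squared distance is at least $\frac13\Tr Z^*Z\ge\frac16$. So (E) holds. Since $\cS[I]$ is a multiple of $I$, the density is a semicircle and Theorem \ref{thm:univ}(ii) applies.
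\end{remark}

\section{Proof of the loop equations}\label{sec:loop}

Replacing $H$ by $\gamma H$ changes none of $x_i$, $s$, $\nu$. We therefore assume $\gamma=1$ in the rest of the paper. The proof has three steps. Integration by parts gives two matrix identities. The second of them controls the overlaps of eigenvectors near the edge. This control then turns both identities into scalar equations.

\subsection{Stability}
By \eqref{cd} we can write $N\E w_{ab}w_{cd}=\kappa_{\mathrm d}(ab,cd)+\kappa_{\mathrm c}(ab,cd)$, as in \cite{EKS}, with
\[
|\kappa_{\mathrm d}(ab,cd)|\lesssim\varpi_{a-d}\varpi_{b-c},\qquad|\kappa_{\mathrm c}(ab,cd)|\lesssim\varpi_{a-c}\varpi_{b-d},\qquad\varpi_k:=(1+|k|)^{-2}.
\]
Split $\cS=\cS_0+\cS_1$ and $\cT=\cT_0+\cT_1$, where $\cS_0,\cT_1$ are built from $\kappa_{\mathrm d}$ and $\cS_1,\cT_0$ from $\kappa_{\mathrm c}$. Writing out the indices shows that, for any four vectors,
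\begin{equation}\label{twist}
\av{\cS_1[\mathbf x\mathbf y^\top]\mathbf v\mathbf w^\top}=\av{\cT_0[\mathbf x\mathbf v^\top]\mathbf y\mathbf w^\top},\qquad
\av{\cT_1[\mathbf x\mathbf y^\top]\mathbf v\mathbf w^\top}=\av{\cS_0[\mathbf x\mathbf v^\top]\mathbf y\mathbf w^\top}.
\end{equation}
Let $\cK\in\{\cS,\cT\}$. Summing the kernels and using the Schur test gives
\begin{equation}\label{schur}
|\av{\cK[Y_1]Y_2}|\lesssim\|Y_1\|_{\max}\|Y_2\|_{\max},\qquad\hs{\cK_1[Y]}\lesssim N^{-1}\hs Y,\qquad\E|\Tr WY|^2\lesssim\hs Y^2 .
\end{equation}
Also $|\cK_0[Y]_{ab}|\lesssim\varpi_{a-b}\hs Y$. Hence $\|\cK[Y]\|\lesssim\hs Y$, and
\begin{equation}\label{smooth}
\|Y\|\lesssim\|\mathcal L[Y]\|+\hs Y\qquad\text{for }\mathcal L\in\{\cB,\cB^*,\cB_\times,\cB_\times^*\}.
\end{equation}

\begin{proposition}[The stability operator]\label{prop:B}\
\begin{enumerate}[(i)]
\item We have $\|M\|+\|M^{-1}\|\lesssim1$, and $\|M(z)-M\|\lesssim|z-\tau|^{1/2}$ for $|z-\tau|\le c$.
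\item The kernel of $\cB$ is spanned by a Hermitian matrix $B\sim1$, which we normalise by $\av B=1$. All other singular values of $\cB$ are $\gtrsim1$. The kernel of $\cB^*$ is spanned by $P:=\cS[B]=M^{-1}BM^{-1}\sim1$.
\item We have $\av{PM^2}=1$ and $\av{PMPB}=-1$.
\end{enumerate}
\end{proposition}

Parts (i) and (ii) are contained in \cite[Corollaries 4.3 and 4.8, Lemma 4.6, Proposition 4.12]{AEKS}; the formula for $P$ follows from $\cB^*[Y]=Y-\cS[MYM]$. Part (iii) and the next proposition are proved in Section \ref{sec:mde}.

\begin{proposition}[The crossed stability operator]\label{prop:X}
Suppose $\nu\le N^{-1/6}$. There are matrices $R$, $L$ and $X=R\bar B^{-1}$ of norm $\lesssim1$, and $\nu'\in\mathbb C$ with $|\nu'|\sim\nu$, with the following properties.
\begin{enumerate}[(i)]
\item $R=R^\top$, $\av{X^*R}=1$ and $\cB_\times^*[L]=\nu'R$. If $H$ is real, then $\nu=0$ and we can take $X=I$.
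\item If $\av{R^*E}=0$, then $E=\cB_\times^*[Y]$ for some $Y$ with $\|Y\|\lesssim\|E\|$.
\item Up to errors $O(\sqrt\nu)$ we have $\av{L^*MX\bar M}=1$ and
\[
\av{\cT[R]R^*PM}=\av{\cT[R]\bar BL^*M}=\av{PRL^*M}=-1 .
\]
\end{enumerate}
\end{proposition}

\subsection{Probabilistic bounds}
Put $\Delta=G-M$ and $D=WG+\cS[G]G$. From \eqref{mde} at $\tau$ we get the exact identity
\begin{equation}\label{exact}
G=M-MD+M(\cS[\Delta]+z-\tau)G,\quad\text{that is,}\quad\cB[\Delta]=-MD+M\cS[\Delta]\Delta+(z-\tau)MG.
\end{equation}
For $\zeta\in\DD_{1/20}$ let
\[
\psi=N^{-1/3}\big(|\zeta|^{1/2}+|\Im\zeta|^{-1}\big),\qquad\Lambda=\psi/|\Im z|.
\]
The local law and the bound on $D$ from \cite[Theorem 2.6, Proposition 3.6]{AEKS}, together with Proposition \ref{prop:B}(i), give
\begin{equation}\label{ll}
\av{\mathbf x,\Delta\mathbf y}\prec\psi,\qquad\|G\mathbf x\|^2\prec\Lambda,\qquad\av{ED}\prec\psi^2
\end{equation}
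for deterministic unit vectors and deterministic $\|E\|\le1$. The second bound follows from the first because $G^*G=\Im G/\Im z$ and $M=M^*$.

Let $u_i$ be orthonormal eigenvectors of $H$, chosen real if $H$ is real. Rigidity and delocalisation \cite[Corollaries 2.7--2.9, Theorem 4.1]{AEKS} give, for $0\le j\le cN$,
\begin{equation}\label{rig1}
x_{i_0-j}\prec(1+j)^{2/3},\qquad\av{\mathbf x,u_{i_0-j}}\prec N^{-1/2}.
\end{equation}
They also give, for every $\epsilon>0$ and with very high probability,
\begin{equation}\label{rig2}
x_i\gtrsim N^{2/3}\quad(i>i_0),\qquad -x_{i_0-j}\gtrsim j^{2/3}\quad(j\ge N^\epsilon).
\end{equation}
None of these results uses \eqref{full}. All functions of resolvents below are bounded by a fixed power of $N$, so bounds in the sense of $\prec$ imply the corresponding moment bounds.

We need one integration by parts formula. It is a low-order substitute for the cumulant expansion of \cite{EKS}, and it is proved in the appendix. For a function $f$ on Hermitian matrices, define $\partial_\beta f$ so that the derivative in direction $V$ is $\partial_Vf=\sum_\beta V_\beta\partial_\beta f$. Fix a power of two $\ell\sim N^{1/8}$. Let $\mathcal W_\alpha$ be the set of Hermitian matrices obtained from $W$ by multiplying the entries at distance less than $\ell$ from $\alpha$ by numbers in $[0,1]$.

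\begin{lemma}\label{lem:ibp}
For $k\le2$ let $f_k=\max_{\beta_1,\dots,\beta_k}\big\|\sup_{\mathcal W_\alpha}|\partial_{\beta_1}\cdots\partial_{\beta_k}f|\big\|_{L^4}$, where for $k=2$ the maximum is restricted to $\dist(\alpha,\beta_i)<\ell$. Then
\[
\Big|\E w_\alpha f(W)-\sum_\beta\E[w_\alpha w_\beta]\,\E\partial_\beta f(W)\Big|\lesssim N^{-3/2}f_2+N^{-2}(f_0+f_1).
\]
\end{lemma}

The first two bounds in \eqref{ll} hold uniformly on $\mathcal W_{ab}$. Indeed, let $\mathcal N_a=\{c:|c-a|<\ell\}$, and let $Q$ be the coordinate projection onto $\mathcal N_a\cup\mathcal N_b$. An element of $\mathcal W_{ab}$ is $W-V$ with $V=QVQ$ and $\|V\|\prec\ell N^{-1/2}$. Its resolvent is $G+GV(1-QGV)^{-1}QG$. Since $\ell\psi\ll1$, we have $\|QGQ\|+\|QG\mathbf y\|+\|QG^*\mathbf x\|\prec1$. So $\av{\mathbf x,G\mathbf y}$ changes by $O_\prec(\ell N^{-1/2})$, which is smaller than $\psi$.

To treat both stability operators at once, let $(Y^\sharp,\cK,\cB_\sharp)$ stand for either $(Y,\cS,\cB)$ or $(Y^\top,\cT,\cB_\times)$. Let $W'$ be an independent copy of $W$, with expectation $\E'$.

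\begin{lemma}\label{lem:id}\
\begin{enumerate}[(i)]
\item Let $\zeta\in\DD_\delta$ with $\delta$ small, and let $\Phi$ be a $(\delta,k)$-observable. Then, with $C=C(k)$,
\begin{equation}\label{id1}
\E\Big[\big(N^{2/3}\av{\cS[\Delta]\Delta PM}+\zeta\big)\Phi+\nabla\Phi[\Gamma(\zeta,\cdot)]\Big]=O(N^{-1/6+C\delta}),
\end{equation}
where $\Gamma(\zeta,\xi)=N\sum_{i,j}g_i(\zeta)g_j(\xi)^2\,\E'(u_i^*PMW'u_i)(u_j^*W'u_j)$.
\item Let $\zeta,\xi\in\DD_{1/20}$, let $E,Y$ be deterministic of norm $\lesssim1$, and put $Z=G(\zeta)EG(\xi)^\sharp$. Then
\begin{multline}\label{id2}
\E\av{Y^*\cB_\sharp[Z]}=\E\big\langle Y^*M\big(EG(\xi)^\sharp+\cS[\Delta(\zeta)]Z+\cK[Z]\Delta(\xi)^\sharp+N^{-2/3}\zeta Z\big)\big\rangle\\
+O_\prec\big(N^{-1/2}(\Lambda(\zeta)+\Lambda(\xi))\big).
\end{multline}
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Pair \eqref{exact} with $P$. As $\cB^*[P]=0$ and $\av{PM^2}=1$,
\[
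N^{2/3}\av{PMD}=N^{2/3}\av{\cS[\Delta]\Delta PM}+\zeta+O_\prec(|\zeta|\psi).
\]
Apply Lemma \ref{lem:ibp} to each term of $\av{PMWG}\Phi=N^{-1}\sum_{a,b}w_{ab}(GPM)_{ba}\Phi$. The derivative of $G$ cancels $\av{PM\cS[G]G}\Phi$. The derivative of $\Phi$ gives $\E'\av{PMW'G}\partial_{W'}\Phi=-N^{-2/3}\nabla\Phi[\Gamma(\zeta,\cdot)]$.

It remains to bound the error. We have $f_0+f_1\lesssim N^{C\delta}$. By \eqref{ll}, the first and second derivatives of $s(\xi)$ are $O_\prec(N^{-2/3}\Lambda)$. So the terms of $f_2$ in which $\Phi$ is differentiated are $O(N^{-1/3+C\delta})$. The other terms have the form $G_{bc}G_{de}(GPM)_{fa}\Phi$, where each of the pairs $(c,d)$, $(e,f)$ has one index in $\mathcal N_a$ and the other in $\mathcal N_b$. Three of the six indices thus belong to $\mathcal N_a$ and three to $\mathcal N_b$, so one factor has an index of each kind. Since $MPM=B$, that factor is $O_\prec(\psi+m_{ab})$, where
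\[
m_{ab}^2=\sum_{c\in\mathcal N_a,\,d\in\mathcal N_b}\big(|M_{cd}|^2+|B_{cd}|^2\big),\qquad N^{-2}\sum_{a,b}m_{ab}\lesssim\ell N^{-1/2}\lesssim N^{-1/3}.
\]
After multiplication by $N^{2/3}$, the total error is of order $N^{2/3}\cdot N\cdot N^{-3/2}\cdot N^{-1/3+C\delta}=N^{-1/6+C\delta}$.

(ii) Multiply the first form of \eqref{exact} by $EG(\xi)^\sharp$ from the right and pair it with $Y$. Apply Lemma \ref{lem:ibp} to $\av{Y^*MWZ}$, using
\[
\E'W'\partial_{W'}Z=-\cS[G(\zeta)]Z-\cK[Z]G(\xi)^\sharp .
\]
Inserting $G(\xi)^\sharp=M^\sharp+\Delta(\xi)^\sharp$ in the last term gives the main terms of \eqref{id2}. Every term in a derivative of $(ZY^*M)_{ba}$ has one factor $\av{\mathbf x,Z\mathbf y}\prec\Lambda(\zeta)+\Lambda(\xi)$, and its other factors are $O_\prec(1)$. This gives the error bound.
\end{proof}

\subsection{Eigenvector overlaps}
For a random matrix $Y$ let $|Y|_{\mathrm w}=\sup\|\av{EY}\|_{L^2}$, the supremum being over deterministic $\|E\|\le1$. We say that $Y$ has \emph{profile} $cE$ \emph{with error} $e$ if $|Y-cE|_{\mathrm w}\lesssim N^{C\delta}e$, where $c$ is a random scalar and $E$ is deterministic and bounded. Profiles are compatible with transposition, conjugation and multiplication by bounded deterministic matrices. Set
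\[
n=\lfloor N^{\eps/10}\rfloor,\qquad J=\{i_0-n+1,\dots,i_0\},\qquad e_0=nN^{-\eps/2}.
\]
If $\nu<N^{-1/3+\eps}$, we take $R,X$ from Proposition \ref{prop:X} and define the overlaps
\[
\omega_{ij}=\av{X\bar u_j,u_i}=u_j^\top X^*u_i .
\]
If $\nu\ge N^{-1/3+\eps}$, we put $R=X=0$, so that $\omega_{ij}=0$.

\begin{proposition}\label{prop:que}
For $i,j\in J$, the matrix $Nu_iu_j^*$ has profile $\delta_{ij}B$ and the matrix $Nu_iu_j^\top$ has profile $\omega_{ij}R$, both with error $e_0$.
\end{proposition}

\begin{proof}
Let $E=\cB_\sharp^*[Y]$ and use \eqref{id2} with $\zeta,\xi\in\{\pm\ii n\}$. For these parameters $\psi\Lambda\sim1$. Hence \eqref{schur} and \eqref{ll} give $\E\av{E^*Z}\prec\|E\|\|Y\|$. Combine the four choices of signs to replace both resolvents by their imaginary parts. This yields
\[
N^{1/3}\,\E\sum_{i,j}\frac{n^2\,|\av{u_i,Eu_j^\sharp}|^2}{(x_i^2+n^2)(x_j^2+n^2)}\prec\|E\|\|Y\|,
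\]
where $u_j^\sharp$ is $u_j$ or $\bar u_j$, respectively. All terms are non-negative, and $|x_i|\le n$ on $J$ with very high probability. Therefore
\begin{equation}\label{que}
\E|\av{u_i,Eu_j^\sharp}|^2\prec n^2N^{-1/3}\|E\|\|Y\|,\qquad i,j\in J.
\end{equation}

Now let $\|E\|\le1$ be arbitrary. By Proposition \ref{prop:B}(ii) and \eqref{smooth}, $E-\av{BE}I=\cB^*[Y]$ with $\|Y\|\lesssim1$. So \eqref{que} gives the first profile. If $\nu\ge N^{-1/3+\eps}$, then $E=\cB_\times^*[Y]$ with $\|Y\|\lesssim N^{1/3-\eps}$, and \eqref{que} gives the second. If $\nu<N^{-1/3+\eps}$, we apply \eqref{que} to $E-\av{R^*E}X$ instead, using Proposition \ref{prop:X}(ii).
\end{proof}

Suppose $\nu<N^{-1/3+\eps}$. Transposing the second profile and testing it against $X^*$ gives $\omega_{ji}=\omega_{ij}$ up to an $L^2$ error $N^{C\delta}e_0$. The first profile gives, with the same error,
\[
\sum_{i=1}^N|\omega_{ij}|^2=\|X\bar u_j\|^2=\av{X^*X\bar B}=1 .
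\]
In both regimes of $\nu$ we define
\[
p_{ij}=\frac{\min\{|\omega_{ij}|^2,|\omega_{ji}|^2\}}{\max\{1,\max_{k\in J}\|X\bar u_k\|^2\}}\quad(i,j\in J),\qquad p_{ij}=0\quad\text{otherwise}.
\]
This matrix is symmetric and its row sums are at most one. For $i,j\in J$,
\begin{equation}\label{p}
\E\big|p_{ij}-|\omega_{ij}|^2\big|+\E|p_{ij}-\bar\omega_{ij}\omega_{ji}|\lesssim N^{C\delta}ne_0 .
\end{equation}

\subsection{Closing the equations}
\begin{proof}[Proof of Theorem \ref{thm:loop}]
Fix $\zeta,\xi\in\DD_\delta$ and abbreviate $g_i=g_i(\zeta)$, $h_i=g_i(\xi)$. We write $\simeq$ for equality up to an $L^1$ error $O(N^{C\delta}n^{-1/6})$. This relation survives multiplication by factors $O_\prec(N^{C\delta})$ and application of $\nabla\Phi$. For small $\delta$ its error is $O(N^{-\eps/100})$. Note that $n^3e_0\le n^{-1/6}$, and that $\sqrt\nu\le e_0$ when $\nu<N^{-1/3+\eps}$. By \eqref{ll} and \eqref{rig2},
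\begin{equation}\label{tail}
\sum_i|g_i|^2=\frac{\Im s(\zeta)}{\Im\zeta}\prec N^{2\delta},\qquad\sum_{i\notin J}|g_i|^2\prec n^{-1/3}.
\end{equation}

\emph{Step 1: the rule for $\cK_0$.} We can write
\[
\av{\cK_0[Y_1]Y_2}=N^{-1}\sum_{a,b}\varpi_{a-b}(Y_2)_{ba}\av{E^{ab}Y_1}
\]
with deterministic $\|E^{ab}\|\lesssim1$, and likewise with $Y_1,Y_2$ exchanged. Suppose that $Y_k$ has profile $c_kE_k$ with error $e\ge1/N$, and that $\|Y_k\|_{\max}+|c_k|\prec N^{C\delta}$. Replacing first $Y_1$ and then $Y_2$ by its profile, and using $\av{\cK_1[E_1]E_2}=O(1/N)$, we obtain
\begin{equation}\label{rule}
\E\big|\av{\cK_0[Y_1]Y_2}-c_1c_2\av{\cK[E_1]E_2}\big|\lesssim N^{C\delta}e .
\end{equation}
In all applications the bound on $\|Y_k\|_{\max}$ follows from \eqref{ll} or \eqref{rig1}.

\emph{Step 2: truncations and profiles.} Let $\hat\Delta=N^{1/3}\Delta$ and $\hat Z=N^{-1/3}G(\zeta)XG(\xi)^\top$. Their truncations to $J$ are
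\[
\hat\Delta_J(\zeta)=\sum_{i\in J}g_i\,Nu_iu_i^*,\qquad\hat Z_J=\sum_{i,j\in J}g_ih_j\bar\omega_{ij}\,Nu_iu_j^\top .
\]
By \eqref{tail}, in the norm $N^{-1/2}\hs\cdot$ these four matrices are $O_\prec(N^{C\delta})$, and the truncation errors are $O_\prec(N^{C\delta}n^{-1/6})$. By \eqref{schur} we may therefore truncate both arguments of $\av{\cK_1[\cdot]\,\cdot}$. The last bound in \eqref{schur} allows us to restrict the sum defining $\Gamma$ to $J$ as well.

Cauchy--Schwarz and \eqref{tail} also give $N^{-1}\Tr|\hat Z-\hat Z_J|\prec N^{C\delta}n^{-1/6}$. With Proposition \ref{prop:que} and \eqref{p}, this shows that $\hat Z$ has profile $\Pi(\zeta,\xi)R$ with error $n^{-1/6}$.

Next, $\hat\Delta(\zeta)$ has profile $s(\zeta)B$ with error $N^{-1/3}$. Indeed, if $E^*-\av{BE^*}I=\cB^*[Y]$ with $\|Y\|\lesssim1$, then \eqref{exact}, \eqref{schur} and \eqref{ll} give
\[
\av{E\Delta}-\av{EB}\av\Delta=\av{Y^*\cB[\Delta]}\prec\psi^2 .
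\]

\emph{Step 3: the first equation.} Sums now run over $J$. By \eqref{rule} and Proposition \ref{prop:B}(iii),
\[
\av{\cS_0[\hat\Delta]\hat\Delta PM}\simeq s(\zeta)^2\av{PBPM}=-s(\zeta)^2 .
\]
For the part with $\cS_1$ we truncate, apply \eqref{twist}, and use \eqref{rule} with error $e_0$ in each term. Since $\bar R=R^*$,
\begin{align*}
\av{\cS_1[\hat\Delta]\hat\Delta PM}&\simeq\sum_{i,j}g_ig_j\av{\cT_0[Nu_iu_j^\top]N\bar u_iu_j^*PM}\\
&\simeq\sum_{i,j}g_ig_j|\omega_{ij}|^2\av{\cT[R]R^*PM}\simeq-\Pi(\zeta,\zeta).
\end{align*}
The last step uses Proposition \ref{prop:X}(iii) and \eqref{p}; it is trivial if $\omega=0$. In the same way,
\begin{align*}
\Gamma(\zeta,\xi)&\simeq\sum_{i,j}g_ih_j^2\Big(\av{\cS_0[Nu_iu_j^*]Nu_ju_i^*PM}+\av{\cT_0[Nu_iu_j^\top]N\bar u_ju_i^*PM}\Big)\\
&\simeq-\sum_{i,j}g_ih_j^2(\delta_{ij}+p_{ij})\simeq-\partial_\xi(\Pi_0+\Pi)(\zeta,\xi).
\end{align*}
Inserting these three relations into \eqref{id1} proves \eqref{loop1}. If $\nu\ge N^{-1/3+\eps}$, then $p=0$ by construction. If $H$ is real, then $p_{ij}=\delta_{ij}$ on $J$, and \eqref{tail} lets us replace $p$ by $I$ here and in Step 4.

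\emph{Step 4: the second equation.} Let $\nu<N^{-1/3+\eps}$, and use \eqref{id2} in the transposed case with $E=X$ and $Y=L$. The left side equals $\bar\nu'N^{1/3}\E\av{R^*\hat Z}$. By Step 2 this is
\[
a\,\E\Pi(\zeta,\xi)+O(|a|N^{-\eps/100}),\qquad a:=N^{1/3}\bar\nu'\av{R^*R}.
\]
On the right side, the first term is $\simeq\av{L^*MX\bar M}\simeq1$ and the fourth is $\simeq0$. The second and third terms split into the following four contributions:
\begin{align*}
\av{\cS_0[\hat\Delta(\zeta)]\hat ZL^*M}&\simeq s(\zeta)\Pi(\zeta,\xi)\av{PRL^*M},\\
\av{\cT_0[\hat Z]\hat\Delta(\xi)^\top L^*M}&\simeq s(\xi)\Pi(\zeta,\xi)\av{\cT[R]\bar BL^*M},\\
\av{\cS_1[\hat\Delta(\zeta)]\hat ZL^*M}&\simeq\sum_{i,j,k}g_kg_ih_j\bar\omega_{ij}\av{\cT_0[Nu_ku_i^\top]N\bar u_ku_j^\top L^*M}\\
&\simeq\sum_{i,j}p_{ij}g_ih_jg_j\av{\cT[R]\bar BL^*M},\\
\av{\cT_1[\hat Z]\hat\Delta(\xi)^\top L^*M}&\simeq\sum_{i,j,k}h_kg_ih_j\bar\omega_{ij}\av{\cS_0[Nu_iu_k^*]Nu_ju_k^\top L^*M}\\
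&\simeq\sum_{i,j}p_{ij}g_ih_jh_i\av{PRL^*M}.
\end{align*}
By Proposition \ref{prop:X}(iii) all four deterministic coefficients are $-1+O(\sqrt\nu)$. This proves \eqref{loop2}.
\end{proof}

\section{Analysis of the Matrix Dyson equation}\label{sec:mde}

\subsection{The solution near the edge}
Let $U$ be independent of $H$, and let it be a GOE matrix ($\chi=1$) or a GUE matrix ($\chi=0$). We put $H_t=H+\sqrt t\,U$ and $m=\av M$, and mark all quantities belonging to $H_t$ by the index $t$.

\begin{lemma}\label{lem:shape}
Proposition \ref{prop:B}(iii) holds, and near $\tau$ we have
\begin{equation}\label{msqrt}
\av{M(z)}=m+\sqrt{z-\tau}+O(|z-\tau|).
\end{equation}
Uniformly in $0\le t\le N^{-1/4}$, the matrix $H_t$ satisfies (A), (B), (CD), (E), (G) at a regular right edge $\tau_t$ with the same index $i_0$. Moreover $\gamma_t=1+O(t)$, $\nu_t=\nu+O(t)$, and
\begin{equation}\label{taut}
\tau_t=\tau-tm-\frac{t^2}4+O\Big(t^3+\frac tN\Big),\qquad\partial_t\tau_t=-\av{M_t(\tau_t)}+O\Big(\frac1N\Big).
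\end{equation}
\end{lemma}

\begin{proof}
We have $\cS_t[Y]=\cS[Y]+t\av Y+eY^\top$ with $e=\chi t/N$, so (A), (B) and (E) are clear. Functions of $W+\sqrt tU$ with separated supports are independent given $W$. Their joint cumulants are thus those of their conditional expectations given $W$, and \eqref{cd} follows from Jensen's inequality. For single entries, adding $U$ does not change cumulants of order $k\ge3$. So (CD) holds.

Clearly $\av{PM^2}=\av B=1$. Put $\sigma=\av{PMPB}=\av{P\,BM^{-1}B}$, which is real. A matrix $M'=M+\Delta$ solves the Dyson equation of $H_t$ at $z$, apart from the sign condition, if and only if
\begin{equation}\label{ls}
\cB[\Delta]=M\cS[\Delta]\Delta+M(w+eM'^\top)M',\qquad w:=z-\tau+t\av{M'}.
\end{equation}
Write $\Delta=\theta B+Y$ with $\av Y=0$. The linearisation in $(Y,w)$ at the origin is $\cB[Y]-wM^2$. It has a bounded inverse in operator norm, by Proposition \ref{prop:B}(ii), \eqref{smooth} and $\av{PM^2}=1$. By the implicit function theorem, all small solutions are given by bounded analytic functions $Y(\theta,e)$ and $w(\theta,e)$ on a polydisc of radius $\sim1$. By uniqueness, $Y$ is Hermitian and $w$ is real for real arguments. As $\cB[B]=0$, both functions are $O(|\theta|^2+|e|)$. Pairing \eqref{ls} with $P$ then gives
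\[
w(\theta,e)=-\sigma\theta^2+O(|\theta|^3+|e|).
\]
For $t=0$ and $z$ near $\tau$, the matrix $M(z)$ is such a solution, with $\theta=\av{M(z)}-m$ and $w=z-\tau$. Since $|\theta|^2\lesssim|z-\tau|$, we have $\sigma\ne0$. For real $z\uparrow\tau$ we have $\Im\theta=\pi\varrho(z)=(1+o(1))\sqrt{\tau-z}$. This forces $\sigma=-1$ and gives \eqref{msqrt}.

For general $t$, the relation between $z$ and $\theta$ is
\[
z=f_t(\theta):=\tau-tm-t\theta+w(\theta,\chi t/N).
\]
The function $f_t$ has a unique small critical point $\theta_t=t/2+O(t^2+t/N)$, which is real. Put $\tau_t=f_t(\theta_t)$. Then $f_t-\tau_t=\phi_t^2$, where $\phi_t$ is conformal on a disc of radius $\sim1$, real on the real axis, and $\phi_t'(\theta_t)=1+O(t)$. The choice $\theta=\phi_t^{-1}(\sqrt{z-\tau_t})$ gives a bounded analytic solution on an upper half disc around $\tau_t$ of radius $c\sim1$.

Near $\tau+\ii c/2$ this solution is within $O(t)$ of $M(z)$, and $\Im M(z)\gtrsim1$ there. So it has positive imaginary part and equals $M_t(z)$ near that point. By analyticity it equals $M_t(z)$ on the half disc. Together with $\|M_t(z)\|\le1/\Im z$ this proves (G). It also shows that $\tau_t$ is a regular right edge with $\gamma_t=1+O(t)$ and $\|M_t(\tau_t)-M\|\lesssim t$. Hence $\nu_t=\nu+O(t)$. The formulas \eqref{taut} follow from $\tau_t=f_t(\theta_t)$, $\partial_t\tau_t=(\partial_tf_t)(\theta_t)$ and $\av{M_t(\tau_t)}=m+\theta_t$. Finally, $\sqrt t\|U\|=o(1)$ with very high probability, while the gap in \eqref{rig2} has size of order one. By Weyl's inequality $i_0$ does not depend on $t$.
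\end{proof}

\subsection{Approximate time reversal}
Put $V=MW$. Then $\cB[Y]=Y-\E VYV^*$ and $\cB_\times[Y]=Y-\E VY\bar V^*$, while $\E V^*PV=P$ and $\E\bar V\bar B\bar V^*=\bar B$. Expanding the left side below, we obtain for every $X$
\begin{equation}\label{dirichlet}
\E\big\|P^{1/2}(VX-X\bar V)\bar B^{1/2}\big\|_{\mathrm{hs}}^2=2\Re\av{X^*P\,\cB_\times[X\bar B]}.
\end{equation}
A small defect therefore produces a matrix that almost intertwines $V$ and $\bar V$. The exact version of this Cauchy--Schwarz argument is known for transfer operators of matrix product states \cite{PWSVC}.

\begin{proof}[Proof of Proposition \ref{prop:X}]
Choose $R_0,L_0$ with $\hs{R_0}=\hs{L_0}=1$, $\cB_\times[R_0]=\nu L_0$ and $\cB_\times^*[L_0]=\nu R_0$. By \eqref{smooth}, any such pair with a sufficiently small singular value is bounded in operator norm. Let $R$ be the positive multiple of $R_0$ for which $X=R\bar B^{-1}$ satisfies $\av{X^*R}=1$. Then $\hs R\sim1$. If $H$ is real, then $M$ and $B$ are real and $\cB_\times=\cB$, so $\nu=0$ and we can take $R=B$.

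In this proof $\approx$ denotes an error $O(\sqrt\nu)$ in $\hs\cdot$, taken in mean square for random matrices. By \eqref{dirichlet},
\begin{equation}\label{inter}
VX\approx X\bar V .
\end{equation}
For deterministic $Y$ we have $\E\hs{WY}^2+\E\hs{YW}^2\lesssim\hs Y^2$. By duality, we may therefore multiply \eqref{inter} by bounded deterministic matrices and by one factor $W$ or $\bar W$, and then take the expectation. This gives $\cB[X\bar BX^*]\approx0$, $\cB^*[\overline{X^*PX}]\approx0$ and $\cB_\times^*[PX]\approx0$. By Proposition \ref{prop:B}(ii), $X\bar BX^*$ is close to a multiple of $B$, and $X^*PX$ is close to a multiple of $\bar P$. Taking the trace of the first and pairing the second with $\bar B$ identifies the multiples:
\begin{equation}\label{unitary}
X\bar BX^*\approx B,\qquad X^*PX\approx\bar P,\qquad X^*B^{-1}R\approx I.
\end{equation}
The third relation follows from the first, because $\hs{Y^*Y-I}=\hs{YY^*-I}$ for $Y=B^{-1/2}X\bar B^{1/2}$.

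\emph{The second singular value.} Suppose that the second smallest singular value $\nu_2$ of $\cB_\times$ is small, and let $R'\perp R$ be a normalised singular vector for it. Then $\|R'\|\lesssim1$, and $X'=R'\bar B^{-1}$ satisfies \eqref{inter} with error $O(\sqrt{\nu_2})$. As above, $R'X^*=X'\bar BX^*=c'B+O(\sqrt{\nu_2})$ for some $c'$. Multiplying by $B^{-1}R$ gives $R'=c'R+O(\sqrt{\nu_2})$. Orthogonality now forces $\nu_2\gtrsim1$. With \eqref{smooth} this proves (ii). Since $\cB_\times$ commutes with transposition and $\nu$ is simple, it also shows that $R^\top=\pm R$.

\emph{The matrix $L$.} We have $\cB_\times^*[\cT[R]]=\cT[\cB_\times[R]]\approx0$ and $M\cT[R]\bar M\approx R$. So $PX$ and $\cT[R]$ both have Hilbert--Schmidt norm $\sim1$, and both are close to multiples of $L_0$. Let $L\approx PX$ be such a multiple. Then $\cB_\times^*[L]=\nu'R$ with $|\nu'|\sim\nu$, and $\cT[R]\approx bPX$ with $|b|\sim1$. Using $MP=BM^{-1}$ and \eqref{unitary}, we get
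\begin{equation}\label{b}
R\approx b\,MPX\bar M,\qquad b\,M^{-1}X\bar M\approx B^{-1}R,\qquad b\,X^*M^{-1}X\approx\bar M^{-1}.
\end{equation}
Consequently
\[
-1=\av{PBM^{-1}B}\approx\av{(X^*PX)\bar B(X^*M^{-1}X)\bar B}\approx b^{-1}\av{\bar P\bar B\bar M^{-1}\bar B}=-b^{-1},
\]
so $b\approx1$. By \eqref{unitary}, each of the three traces in the display of (iii) is now $\approx\av{PBPM}=-1$. The complex conjugate of $\av{L^*MX\bar M}$ is $\approx\av{X^*MPX\bar M}\approx\av{X^*R}=1$. This proves (iii).

\emph{Exclusion of the symplectic case.} Suppose $R^\top=-R$, so that $X^\top=-B^{-1}R$. By \eqref{inter} and \eqref{b},
\[
WX\approx M^{-1}X\bar M\bar W\approx B^{-1}R\bar W=-(WX)^\top .
\]
Let $\mathbf x$ be an independent standard complex Gaussian vector. Wick's formula and flatness give
\[
\frac N2\,\E\hs{WX+(WX)^\top}^2=\E|\av{\mathbf x,WX\bar{\mathbf x}}|^2\gtrsim\frac1N\,\E\|\mathbf x\|^2\|X\bar{\mathbf x}\|^2\ge N\hs X^2 .
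\]
This is impossible for large $N$. Hence $R^\top=R$, which completes (i).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(i) Under \eqref{full}, the expectation of any non-negative quadratic form in $W$ is at least $c$ times its expectation for a GUE matrix $U$. For that matrix,
\[
\E\hs{MUX-X\bar M\bar U}^2=\av{M^2}\hs X^2+\hs{X\bar M}^2+O(N^{-1}\hs X^2)\gtrsim\hs X^2 .
\]
Now \eqref{dirichlet} gives $\nu\gtrsim1$.

(ii) Here we use the original normalisation, in which $\cS=\cT=\av\cdot I+O(1/N)$. From $\cB[B]=0$ we get $\av{M^2}=1+O(1/N)$, and from \eqref{mde} we get $M^{-1}-\bar M^{-1}=A-\bar A+O(1/N)$. Up to $O(1/N)$, the operator $\cB_\times$ is $Y\mapsto Y-\av YM\bar M$. This is a bounded rank-one perturbation of the identity, so its smallest singular value is comparable to the modulus of its determinant
\[
1-\av{M\bar M}=\tfrac12\hs{M-\bar M}^2+O(1/N).
\]
Thus $\nu+1/N\sim\hs{A-\bar A}^2+1/N$, and Theorem \ref{thm:univ}(i) applies.
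\end{proof}

\section{Proof of universality}\label{sec:univ}

\subsection{The symmetry class}
We use the following special case of \cite[Theorem 1.12]{BH}. Let $\chi\in\{0,1\}$. Suppose that for every $k\ge0$ and $\Phi=s(\zeta_1)\cdots s(\zeta_k)$,
\begin{equation}\label{bh}
\E\Big[\big(s(\zeta)^2-\zeta+\chi s'(\zeta)\big)\Phi+(1+\chi)\nabla\Phi[\partial_\xi\Pi_0(\zeta,\cdot)]\Big]\to0
\end{equation}
uniformly for $\zeta,\zeta_1,\dots,\zeta_k$ in compact subsets of $\mathbb C\setminus\mathbb R$. Then $\sum_i\delta_{x_i}$ converges in law, in the vague topology, to $\mathrm{Airy}_{2/(1+\chi)}$.

In this subsection we apply Theorem \ref{thm:loop} with $\eps=1/6$. We first need bounds without factors $N^\epsilon$. They follow from \eqref{loop1} by the method of Bourgade, Mody and Pain \cite{BMP}.

\begin{lemma}\label{lem:apriori}
For all $k$, $y\ge1$ and $K\ge1$,
\[
\limsup_N\|s(\ii y)-\sqrt{\ii y}\|_{L^k}\le\frac{C_k}y,\qquad\limsup_N\mathbf P(x_{i_0}>K)\le\frac CK .
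\]
\end{lemma}

\begin{proof}
Let $\Re\zeta\ge0$, $y=\Im\zeta\ge1$ and $|\zeta|\le N^\delta$ with $\delta$ small. Put $s=s(\zeta)$ and $Q=s^2-\zeta$. Then
\begin{equation}\label{sq}
(\Im s)^2\le|s|\Im s\le\dist(s^2,[0,\infty))\le y+|Q| .
\end{equation}
Since $\|p\|\le1$, we have $|\Pi(\zeta,\zeta)|\le\Im s/y$, and $|\partial_\xi(\Pi_0+\Pi)(\zeta,\xi)|\le2\Im s/y^2$ for $\xi\in\{\zeta,\bar\zeta\}$. So \eqref{loop1} with $\Phi=Q^{k-1}\bar Q^k$ gives
\[
\E|Q|^{2k}\lesssim\E\Big[\frac{(y+|Q|)^{1/2}}y|Q|^{2k-1}+\frac{y+|Q|}{y^2}|Q|^{2k-2}\Big]+N^{-c}.
\]
By Young's inequality, $\E|Q|^{2k}\lesssim y^{-k}+N^{-c}$. The first claim follows because $|s(\ii y)+\sqrt{\ii y}|\gtrsim\sqrt y$.

If $x_{i_0}\in[j,j+1]$ and $\zeta=j+\ii$, then $\Im s\ge1/2$. For large $j$, \eqref{sq} and $j\le|s|^2+|Q|$ then force $|Q|\gtrsim\sqrt j$. This has probability $O(j^{-2})$. We sum over $K-1\le j\le N^\delta/2$ and use \eqref{rig1} for larger $j$.
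\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:univ}(i)]
By Lemma \ref{lem:apriori} and \eqref{rig2}, the convergence in the theorem is equivalent to vague convergence of $\sum_i\delta_{x_i}$. On compact subsets of $\mathbb C\setminus\mathbb R$ the functions $s$, $\Pi_0$, $\Pi$ are $O(|s(\ii)|)$, so all their moments are bounded. By \eqref{loop1}, H\"older's inequality and Cauchy's formula, \eqref{bh} therefore follows once
\begin{equation}\label{goal}
\E|\Pi(\zeta,\xi)-\chi\Pi_0(\zeta,\xi)|\to0\quad\text{locally uniformly.}
\end{equation}

\emph{The case $N^{1/3}\nu\to\infty$.} For those $N$ with $\nu\ge N^{-1/6}$ we have $p=0$. For the others we divide \eqref{loop2} by $a$ and get $\E\Pi(\pm\ii,\pm\ii)\to0$ for all choices of signs. Write $g_i=g_i(\ii)$. Since $\Im g_i=|g_i|^2$, it follows that $\E\sum p_{ij}|g_i|^2|g_j|^2\to0$. So for fixed $K$ the pairs with $|x_i|,|x_j|\le K$ contribute $o(1)$ to $\E\sum p_{ij}|g_i||g_j|$. For the remaining pairs we use $\|p\|\le1$ and
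\[
\sum_{|x_i|>K}|g_i|^2\le\frac{2\Im s(\ii K)}K .
\]
By Lemma \ref{lem:apriori} they contribute $O(K^{-1/4})$ in the limit. Letting $K\to\infty$ proves \eqref{goal} with $\chi=0$.

\emph{The case $N^{1/3}\nu\to0$.} Write $g_i=g_i(\zeta)$, $s=s(\zeta)$, and consider
\begin{equation}\label{energy}
\mathcal E(\zeta):=(\Pi_0-\Pi)(\zeta,\bar\zeta)=\sum_i\Big(1-\sum_jp_{ij}\Big)|g_i|^2+\frac12\sum_{i,j}p_{ij}(x_i-x_j)^2|g_i|^2|g_j|^2\ge0 .
\end{equation}
Take the imaginary part of \eqref{loop1} with $\Phi=1$ and divide by $\Im\zeta$. Take \eqref{loop2} with $\xi=\bar\zeta$. By the symmetry of $p$, the results are
\begin{align*}
\E\Big[2\Re s\;\Pi_0(\zeta,\bar\zeta)+2\sum_{i,j}p_{ij}|g_i|^2\Re g_j\Big]&=1+o(1),\\
\E\Big[(a+2\Re s)\,\Pi(\zeta,\bar\zeta)+2\sum_{i,j}p_{ij}|g_i|^2\Re g_j\Big]&=1+o(1).
\end{align*}
The cubic terms cancel in the difference. As $a\to0$, we obtain $\E[\Re s(\zeta)\,\mathcal E(\zeta)]\to0$.

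Let $\zeta=\ii y$ with $y$ large. By Lemma \ref{lem:apriori}, the event $\Re s<1$ has limiting probability $O(y^{-D})$ for every $D$. Since $0\le\mathcal E(\ii y)\le2|s|/y$, we conclude that $\limsup_N\E\mathcal E(\ii y)\lesssim y^{-5}$. For $\zeta$ in a fixed compact set we have $|g_i(\zeta)|\lesssim y|g_i(\ii y)|$, so $\mathcal E(\zeta)\lesssim y^4\mathcal E(\ii y)$ by \eqref{energy}. Letting $y\to\infty$ gives $\E\mathcal E(\zeta)\to0$ locally uniformly. Finally $I-p\ge0$, so $|(\Pi_0-\Pi)(\zeta,\xi)|^2\le\mathcal E(\zeta)\mathcal E(\xi)$. This proves \eqref{goal} with $\chi=1$.

\emph{Necessity.} Suppose that the limit is $\mathrm{Airy}_1$ or $\mathrm{Airy}_2$, but that the corresponding condition on $\nu$ fails. The two processes are different. By the cases already treated, there is then a subsequence along which $a\to a_0\in\mathbb C\setminus\{0\}$.

By Lemma \ref{lem:apriori} and Montel's theorem, $s$ is tight. Any limit $s_\infty$ is a Nevanlinna function whose measure is the limiting point process, and $s_\infty(\ii y)-\sqrt{\ii y}\to0$ in probability. Its Nevanlinna representation thus has no linear term, and
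\[
s_\infty(\zeta)=\lim_{y\to\infty}\Big[\sqrt{\ii y}+\sum_x\Big(\frac1{x-\zeta}-\frac1{x-\ii y}\Big)\Big]
\]
in probability, where $x$ runs over the limiting points. So the point process determines the law of $s_\infty$. In particular,
\[
f(\zeta):=\lim_N\E[\zeta-s(\zeta)^2]=\lim_N\E\Pi(\zeta,\zeta)
\]
is the same function as for the GOE or the GUE, to which Theorem \ref{thm:loop} also applies. Use \eqref{loop2} at $\zeta=\xi=\ii y$, together with $|g_i|\le1/y$, $\sum|g_i|^2=\Im s/y$ and Lemma \ref{lem:apriori}. This gives
\[
(a_0+2\sqrt{\ii y})f(\ii y)=1+O(y^{-3/2}).
\]
For the GUE we have $p=0$ and hence $f=0$, which contradicts this relation. For the GOE the relation holds with $0$ in place of $a_0$. Subtracting gives $a_0f(\ii y)=O(y^{-3/2})$, although $|f(\ii y)|\sim y^{-1/2}$. This is again a contradiction.
\end{proof}

\subsection{Dyson Brownian motion}
We turn to Theorem \ref{thm:univ}(ii). We may assume $\eps\le1/6$, and we take $\eps=1/6$ in the real case. Let $U$ be as in the theorem and $H_t$ as in Lemma \ref{lem:shape}. Fix a sufficiently small $\delta\le\eps/1000$, and put
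\[
T=N^{-1/3+\delta},\qquad\eta_*=N^{-2/3+\delta},\qquad x_i^t=N^{2/3}(\lambda_i(H_t)-\tau_t).
\]
The theorem of Landon and Yau \cite[Theorem 2.2 and Lemma 2.3]{LY}, used for both symmetry classes as in \cite[Section 6]{AEKS}, says the following. Let $V$ be deterministic with $\|V\|\le N^C$, with exactly $i_0$ eigenvalues below $\tau+\eta_*$ and none in $[\tau+\eta_*,\tau+c]$. Suppose that $m_V(z)=\av{(V-z)^{-1}}$ satisfies
\[
\Im m_V(\tau-x+\ii\eta)\sim\sqrt{x+\eta},\qquad\Im m_V(\tau+x+\ii\eta)\sim\frac\eta{\sqrt{x+\eta}}
\]
for $0\le x\le c$ and $\eta_*\le\eta\le10$. Since $T\ge N^{\delta/2}\sqrt{\eta_*}$, the estimate \eqref{rate} then holds for the variables $\tilde\gamma N^{2/3}(\lambda_{i_0-j}(V+\sqrt TU)-\tilde\tau)$. Here
\[
\tilde\tau=v-Tm_V(v),\qquad\tilde\gamma=\big(-T^3m_V''(v)/2\big)^{-1/3},
\]
and $v$ is the point of the gap at which $Tm_V'(v)=1$ and $m_V''(v)<0$.

The averaged local law \cite[Theorem 2.6]{AEKS} bounds $m_H(z)-\av{M(z)}$ by $O_\prec(1/(N\Im z))$. It improves this to $O_\prec(1/(N\dist(z,\supp\varrho)))$ when that distance is at least $\eta_*$. With \eqref{rig1}, \eqref{rig2} and the square-root behaviour of $\varrho$, this shows that $V=H$ satisfies the hypotheses with very high probability. With \eqref{msqrt} it also gives
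\[
T^{-1}\big(m_H(\tau+T^2y)-m\big)=\sqrt y+O_\prec(N^{-3\delta})
\]
on the complex disc $|y-\frac14|\le\frac18$. By Cauchy's estimates, $v=\tau+T^2(\frac14+O_\prec(N^{-3\delta}))$. Hence $\tilde\gamma=1+O_\prec(N^{-3\delta})$ and, by \eqref{taut}, $\tilde\tau=\tau_T+O_\prec(N^{-2/3-\delta})$. Conditioning on $H$ and using $x^T_{i_0-j}\prec1$, we conclude that \eqref{rate} holds for the variables $x^T_{i_0-j}$.

\subsection{Green's function comparison}
It remains to compare the times $0$ and $T$. Our flow does not preserve the covariance of $H$, and the resulting terms are cancelled by the loop equation. Let
\[
s_t(\zeta)=N^{1/3}\av{(H_t-\tau_t-N^{-2/3}\zeta)^{-1}-M_t(\tau_t)}.
\]
We first express the eigenvalues through $s_t$, in the spirit of \cite{LLM}. Put $K=N^{\delta/10}$, $l=N^{-\delta/2}$ and $\eta=N^{-\delta}$. For $y\in l\mathbb Z\cap[-K,K]$ let
\[
S_y=\frac1\pi\int_y^{2K}\Im s_t(x+\ii\eta)\dd x=:\int s_t\dd\mu_y .
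\]
Each $\mu_y$ has total mass zero. Let $\mathfrak n(y)=\#\{i\le i_0:x_i^t\ge y\}$. By \eqref{rig1} and \eqref{rig2}, with very high probability there are at most $K^2$ points in $[-2K,K]$ and none in $[K,cN^{2/3}]$. The points outside $[-2K,K]$ contribute $O(K\eta)$ to $S_y$. Since $K^2\eta/l\to0$, we obtain
\[
\mathfrak n(y+l)-\tfrac14\le S_y\le\mathfrak n(y-l)+\tfrac14 .
\]
Choose a smooth $q\colon\mathbb R\to[0,1]$ that vanishes on $(-\infty,\frac14]$ and equals one on $[\frac34,\infty)$. Then, with very high probability,
\[
\hat x_j:=-K+l\sum_yq(S_y-j)=x^t_{i_0-j}+O(l),\qquad0\le j\le k .
\]
Let $F_K$ be a mollification of $F$ on the scale $1/K$, and put $\Phi=F_K(\hat x_0,\dots,\hat x_k)$. Then
\begin{equation}\label{approx}
\E\Phi=\E F\big((x^t_{i_0-j})_{j=0}^k\big)+O(1/K),
\end{equation}
and each $\Phi_y:=\partial\Phi/\partial S_y$ is a $(\delta,0)$-observable.

\begin{proof}[Proof of Theorem \ref{thm:univ}(ii)]
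Realise $\sqrt tU$ as a matrix Brownian motion. For a resolvent $G$ of $H_t$ we have $\E_U\av{GUGUG}=\av G\av{G^2}+\chi N^{-1}\av{G^3}$. By It\^o's formula and \eqref{taut}, the drift of $s_t(\zeta)$ is therefore
\[
\tfrac12N^{1/3}\partial_\zeta\big(s_t^2+\chi s_t'\big)+O(N^{-1/3}|s_t'|),
\]
up to a term independent of $\zeta$. The covariation of $s_t(\zeta)$ and $s_t(\xi)$ has density $(1+\chi)N^{1/3}\partial_\zeta\partial_\xi\Pi_0(\zeta,\xi)$, with $\Pi_0$ formed from $s_t$. Constants integrate to zero against $\mu_y$, so
\begin{multline*}
\frac{\mathrm d}{\mathrm dt}\E\Phi=\frac{N^{1/3}}2\sum_y\int\partial_\zeta\,\E\Big[\big(s_t^2-\zeta+\chi s_t'\big)\Phi_y+(1+\chi)\nabla\Phi_y[\partial_\xi\Pi_0(\zeta,\cdot)]\Big]\dd\mu_y(\zeta)\\
+O(N^{-1/3+C\delta}).
\end{multline*}
For $t\le T$, Lemma \ref{lem:shape} shows that $H_t$ is real if $\chi=1$, and that $\nu_t\ge N^{-1/3+\eps/2}$ if $\chi=0$. So Theorem \ref{thm:loop} applies to $H_t$ with $p=\chi I$. Undoing the scaling by $\gamma_t$ only replaces the term $\zeta$ by $\gamma_t^3\zeta=(1+O(T))\zeta$. The expectation above is thus $O(N^{-\eps/200})$ on $\DD_{2\delta}$.

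Cauchy's estimate for $\partial_\zeta$, the sum over $y$ and the integral against $\mu_y$ each cost at most $O(N^\delta)$. Since $N^{1/3}T=N^\delta$, the quantity $\E\Phi$ changes by $O(N^{4\delta-\eps/200})$ between the times $0$ and $T$. By \eqref{approx} and the previous subsection, \eqref{rate} follows.
\end{proof}

\appendix
\section{Auxiliary results}

\begin{proof}[Proof of Lemma \ref{lem:ibp}]
Let $W^r$ be $W$ with the entries at distance less than $r$ from $\alpha$ set to zero. Let $r$ run over the scales $0,1,2,4,\dots,\ell/2$, and let $r^+$ be the scale following $r$. The shell $\mathcal A_r=\{\beta:r\le\dist(\alpha,\beta)<r^+\}$ has $O((1+r)^2)$ elements. Telescoping and Taylor expansion at $W^r$ give
\[
f(W)=f(W^\ell)+\sum_r\Big(\sum_{\beta\in\mathcal A_r}w_\beta\,\partial_\beta f(W^r)+e_r\Big).
\]
Here $e_r$ is a function of $W^r$ with $\|e_r\|_{L^2}\lesssim(1+r)^4N^{-1}f_2$. By \eqref{cd} with $k=2$,
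\[
|\E w_\alpha f(W^\ell)|\lesssim N^{-1/2}\ell^{-s_*}f_0\lesssim N^{-2}f_0,\qquad\sum_r|\E w_\alpha e_r|\lesssim N^{-3/2}f_2 .
\]

Fix $\beta\in\mathcal A_r$ and put $h=\partial_\beta f$. Write $h(W^r)=\sum_{r\le\rho\le\ell}h_\rho$, with $\rho$ running over the scales, $h_\rho=h(W^\rho)-h(W^{\rho^+})$ for $\rho<\ell$, and $h_\ell=h(W^\ell)$. Then $\|h_\rho\|_{L^3}\lesssim(1+\rho)^2N^{-1/2}f_2$ for $\rho<\ell$, and $\|h_\ell\|_{L^3}\le f_1$. We claim that
\[
|\E w_\alpha w_\beta(h_\rho-\E h_\rho)|\lesssim(1+\rho)^{-s_*}N^{-1}\|h_\rho\|_{L^3}.
\]
If $\rho\ge2r^+$, this is \eqref{cd} for the pair $w_\alpha w_\beta$ and $h_\rho$. Otherwise $1+\rho\sim1+r$, and it is \eqref{cd} for the pair $w_\alpha$ and $w_\beta(h_\rho-\E h_\rho)$, or Cauchy--Schwarz when $r=0$. In addition,
\[
|\E w_\alpha w_\beta|\,|\E h(W^r)-\E h(W)|\lesssim(1+r)^{2-s_*}N^{-3/2}f_2 .
\]
Summing over $\rho$, we find
\[
\big|\E w_\alpha w_\beta h(W^r)-\E[w_\alpha w_\beta]\,\E h(W)\big|\lesssim(1+r)^{2-s_*}N^{-3/2}f_2+\ell^{-s_*}N^{-1}f_1 .
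\]
The sum of these errors over $\beta\in\mathcal A_r$ and over $r$ is $O(N^{-3/2}f_2+\ell^{2-s_*}N^{-1}f_1)$. The labels with $\dist(\alpha,\beta)\ge\ell$ contribute $O(\ell^{2-s_*}N^{-1}f_1)$ to $\sum_\beta\E[w_\alpha w_\beta]\E\partial_\beta f$. Since $\ell^{2-s_*}\lesssim N^{-1}$, the lemma follows.
\end{proof}

\end{document}
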